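\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corr}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\SS{\mathbb S}
\def\E{\mathbb E}
\def\F{\mathcal F}
\def\I{\mathcal I}
\def\LL{\mathcal L}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}
\title[Entropy of $\F$-stable self-shrinkers]{Entropy and rigidity of $\F$-stable self-shrinkers in arbitrary dimension and codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that an $\F$-stable self-shrinker of dimension $n\ge2$, compact or not, minimizes entropy in its conformal class up to a factor depending only on $n$. Its entropy and codimension are therefore controlled by its intrinsic conformal geometry, and for surfaces by the genus of a bounded piece. We also show that planes and round spheres are the only embedded $\F$-stable self-shrinkers whose symmetry group is irreducible and contains the antipodal map. Neither result assumes anything about the curvature or the codimension.
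\end{abstract}

\section{Introduction}

Singularities of the mean curvature flow are modeled on self-shrinkers, the immersions $x:M^n\to\R^{n+p}$ with
\begin{equation}\label{shrinker}
H=-x^\perp .
\end{equation}
Throughout, a self-shrinker is smooth, connected, without boundary, properly immersed and of polynomial volume growth. For an immersion $\phi$ of $M$ into a Euclidean space, the $\F$-functionals and the entropy are
\[
\F_{x_0,t_0}(\phi)=(4\pi t_0)^{-\frac n2}\int_M e^{-\frac{|\phi-x_0|^2}{4t_0}}d\mu_\phi,\qquad
\lambda(\phi)=\sup_{x_0,t_0}\F_{x_0,t_0}(\phi).
\]
We write $\lambda(M)$ for $\lambda(x)$.

Colding and Minicozzi \cite{CM1} introduced $\F$-stability to single out the singularities that survive perturbation. They proved that the only embedded $\F$-stable hypersurfaces are hyperplanes and round spheres. The notion was carried over to higher codimension by Andrews, Li and Wei \cite{ALW}, Arezzo and Sun \cite{AS}, and Lee and Lue \cite{LL}. In \cite{ALW} the classification is extended to self-shrinkers with parallel principal normal, with a curvature bound in the noncompact case. Some hypothesis is needed: Braxton, Lee and Zhu \cite{BLZ} recently showed that a noncompact M\"obius band in $\R^4$ is $\F$-stable.

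Without a classification, one asks how complicated a stable singularity can be. Colding and Minicozzi \cite{CM2} proved that every self-shrinker lies in a linear subspace of dimension at most $C(n)\lambda(M)$; see Wang \cite{W} for an explicit constant for closed surfaces. So the essential quantity to bound is the entropy. For \emph{closed} $\F$-stable \emph{surfaces} of genus $g$, they obtained $\lambda\le C(1+g)$ \cite{CM2,CM3}. We know of no comparable bound in higher dimensions, or for noncompact self-shrinkers such as the example of \cite{BLZ}. Our main theorem gives one.

\begin{thm}\label{thm-main}
For each $n\ge2$ there is a constant $C(n)$ with the following property. If $x:M^n\to\R^{n+p}$ is an $\F$-stable self-shrinker, then
\[
\lambda(M)\le C(n)\,\lambda(\phi)
\]
for every conformal immersion $\phi$ of $M$ into a Euclidean space of any dimension.
\end{thm}

Thus stability, an infinitesimal condition, forces $M$ to be nearly minimizing among all conformal competitors. The statement fails without stability. Indeed, the standard minimal immersions of round $n$-spheres by spherical harmonics give self-shrinkers in a single conformal class with unbounded entropy.

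Let $V_c(M)$ be the conformal volume of Li and Yau \cite{LY}. Bernstein \cite{B} proved that $V_c(M)\le|\SS^n|\lambda(M)$ for self-shrinkers. For stable ones we get the reverse inequality, up to a constant. Let $\dim\operatorname{span}M$ denote the dimension of the linear span of $x(M)$.

\begin{corr}\label{cor-conf}
Let $M^n$, $n\ge2$, be an $\F$-stable self-shrinker.
\begin{enumerate}
\item If $M$ is closed, then $\lambda(M)+\dim\operatorname{span}M\le C(n)V_c(M)$.
\item If $M$ is conformal to an open subset of the round $n$-sphere, then $\lambda(M)+\dim\operatorname{span}M\le C(n)$.
\end{enumerate}
\end{corr}

The proof sees only a bounded part of $M$. For surfaces this gives the following, where the genus of a non-orientable surface is its number of cross-caps.

\begin{corr}\label{cor-genus}
There are universal constants $R_0$ and $C$ such that the following holds. Let $x:M^2\to\R^{2+p}$ be an $\F$-stable self-shrinker, compact or not, orientable or not. If every component of $x^{-1}(B_{R_0})$ has genus at most $g$, then
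\[
\lambda(M)+\dim\operatorname{span}M\le C(1+g).
\]
\end{corr}

Our second theorem is a classification. It replaces the pointwise conditions of \cite{ALW} by a symmetry condition, and the symmetry group may be finite. It applies, for example, to self-shrinkers with the symmetries of a cube.

\begin{thm}\label{thm-sym}
Let $M^n\subset\R^{n+p}$, $n\ge2$, be an embedded $\F$-stable self-shrinker. Suppose that $M$ is invariant under a subgroup of $O(n+p)$ which contains $-\mathrm{Id}$ and acts irreducibly on the linear span of $M$. Then $M$ is a plane or the round sphere $\SS^n(\sqrt n)$.
\end{thm}

These results fall short of a full classification. We do not decide whether every closed $\F$-stable self-shrinker is round, nor whether the entropy of $\F$-stable self-shrinkers is bounded in terms of $n$ alone.

In section 2 we collect the formulas that we need. In section 3 we sum the stability inequality over the variations $fy^\perp$, with $y$ running through an orthonormal basis, and obtain a scalar inequality free of curvature. Averaging of this kind goes back to Simons \cite{S}, and the fields $y^\perp$ are also the test fields of \cite[Theorem 1.1]{ALW}. The idea of bounding entropy by comparing lower and upper eigenvalue estimates is that of \cite{CM2,CM3}.

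Section 4 proves Theorem \ref{thm-main} and its corollaries. The test functions there are modeled on those of Korevaar \cite{K} and Grigor'yan, Netrusov and Yau \cite{GNY}; Kokarev \cite{Ko} related that method to conformal volume. The constants in that method depend on the dimension of the target. We remove this dependence by using randomly oscillating functions.

Section 5 proves Theorem \ref{thm-sym}. Variations of the form $fH$ were used in \cite{CM3}. Averaging over linear vector fields in the presence of antipodal symmetry is familiar from work on minimal submanifolds of projective spaces and spheres \cite{O,P}. The last section restates the results in terms of entropy stability.

\section{$\F$-stability and the form $\I$}

Put $N=n+p$, let $e_1,\dots,e_N$ be an orthonormal basis of $\R^N$, and write $x_a=\la x,e_a\ra$ and $s=|x|^2$. The entropy of a self-shrinker equals $\F_{0,1/2}$. This is \cite[Lemma 7.10]{CM1}, whose proof does not depend on the codimension. Hence
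\[
d\gamma=\frac{e^{-s/2}\,d\mu}{(2\pi)^{n/2}\lambda(M)}
\]
is a probability measure on $M$. Integrals with no indicated measure, and all $L^2$ norms, are taken over $M$ with respect to $\gamma$.

The operator $\LL=\Delta-\la x,\nabla\cdot\ra$ is symmetric for $\gamma$, and
\begin{equation}\label{basic}
\LL x_a=-x_a,\qquad \LL s=2n-2s,\qquad \int s=n .
\end{equation}
Set $h^2=\int|H|^2$. By \eqref{shrinker} and \eqref{basic} we have $h^2\le n$. If $h=0$ then $M$ is a smooth cone, hence a plane.

For normal fields $V$ and $W$, one of them compactly supported, define
\[
LV=\Delta^\perp V-\nabla^\perp_{x^T}V+\sum_{i,j}\la V,A_{ij}\ra A_{ij}+V,\qquad
\I(V,W)=-\int\la LV,W\ra ,
\]
where $A$ is the second fundamental form. We abbreviate $\I(V)=\I(V,V)$. By \cite[Proposition 5.1]{ALW}, whose computation is local,
\begin{equation}\label{eigen}
LH=2H,\qquad Ly^\perp=y^\perp\quad(y\in\R^N).
\end{equation}

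Vary $M$, $x_0$ and $t_0$ with velocities $V$, $y$ and $\tau$. By \cite[Theorem 4.1]{ALW}, the second variation of $\F$ is, up to a positive factor and the sign of $y$,
\[
\I(V)-\int\Big(2\tau^2|H|^2+4\tau\la H,V\ra+2\la y,V\ra+|y^\perp|^2\Big).
\]
We call $M$ \emph{$\F$-stable} if for every compactly supported $V$ this is nonnegative for some $\tau$ and $y$.

Let $\hat H=H/h$, with $\hat H=0$ if $h=0$. Let $V_1,\dots,V_d$, where $d\le N$, be an $L^2$-orthonormal basis of $\{y^\perp:y\in\R^N\}$. Maximizing over $\tau$ and $y$ shows that $M$ is $\F$-stable if and only if
\begin{equation}\label{stab}
\I(V)+2\Big(\int\la V,\hat H\ra\Big)^2+\sum_{j=1}^d\Big(\int\la V,V_j\ra\Big)^2\ge0
\end{equation}
for all compactly supported $V$.

\begin{lem}\label{lem-form}
Let $f$ and $g$ be smooth functions with compact support.
\begin{enumerate}
\item If $LV=\kappa V$, then $\I(fV,gV)=\int\big(\la\nabla f,\nabla g\ra-\kappa fg\big)|V|^2$.
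\item $\sum_b\I(fe_b^\perp,gx_bH)=\int\big(fg-\la\nabla f,\nabla g\ra\big)|H|^2$.
\item $L(x_ae_b^\perp-x_be_a^\perp)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
If $LV=\kappa V$, then $L(fV)=(\LL f+\kappa f)V+2\nabla^\perp_{\nabla f}V$. Pairing with $gV$ and integrating by parts gives (1).

Since $\nabla^\perp_vy^\perp=-A(v,y^T)$, we have in particular
\begin{equation}\label{Lfy}
L(fy^\perp)=(\LL f+f)y^\perp-2A(\nabla f,y^T).
\end{equation}
This pointwise formula gives $L(x_ae_b^\perp)=-2A(e_a^T,e_b^T)$, which is symmetric in $a$ and $b$. This proves (3).

Finally, $\nabla_v^\perp H=A(v,x^T)$ by \eqref{shrinker}. So \eqref{Lfy} yields
\[
\sum_b\la L(fe_b^\perp),x_bH\ra=-(\LL f+f)|H|^2-\la\nabla f,\nabla|H|^2\ra .
\]
Multiplying by $-g$ and integrating by parts gives (2).
\end{proof}

\section{$\F$-stability and eigenvalues of $\LL$}

By a \emph{random function} we mean a family $f$ of Lipschitz functions on $M$, supported in a fixed compact set and indexed by a probability space. We write $\E$ for the expectation. The \emph{covariance} of $f$ is the integral operator on $L^2(\gamma)$ with kernel $\E\,f(\cdot)f(\cdot)$.

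\begin{prop}\label{prop-scalar}
Let $M$ be $\F$-stable, with $p\ge1$. If the covariance of a random function $f$ has operator norm at most $\Lambda$, then
\begin{equation}\label{scalar}
\E\int\big(f^2-|\nabla f|^2\big)\le\frac{N+2}{p}\,\Lambda\le(n+3)\Lambda .
\end{equation}
\end{prop}

\begin{proof}
Suppose first that $f$ is a single smooth function. Since $\sum_b|e_b^\perp|^2=p$, Lemma \ref{lem-form}(1) and \eqref{eigen} give
\[
\sum_b\I(fe_b^\perp)=p\int\big(|\nabla f|^2-f^2\big).
\]
For a normal field $Z$, regarded as an $\R^N$-valued function, we have
\[
\sum_b\Big(\int\la fe_b^\perp,Z\ra\Big)^2=\Big|\int fZ\Big|^2 .
\]
Summing \eqref{stab} over $V=fe_b^\perp$ therefore gives
\[
p\int\big(f^2-|\nabla f|^2\big)\le2\Big|\int f\hat H\Big|^2+\sum_{j=1}^d\Big|\int fV_j\Big|^2 .
\]
This extends to Lipschitz $f$ by approximation. For a random function, the bound on the covariance, applied to each component of $Z$, gives $\E|\int fZ|^2\le\Lambda\int|Z|^2$. So the expectation of the right side is at most $(2+d)\Lambda\le(N+2)\Lambda$.
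\end{proof}

The operator $-\LL$ is unitarily equivalent to $-\Delta+\frac14(s+|H|^2)-\frac n2$. Since $x$ is proper, its spectrum $0=\mu_0<\mu_1\le\mu_2\le\cdots$ is discrete. The next corollary is not needed later, but it explains what \eqref{scalar} says.

\begin{corr}
If $M^n$ is $\F$-stable in $\R^{n+p}$, then
\[
\sum_{i\ge1}(1-\mu_i)_+\le\frac{n+2}{p}.
\]
\end{corr}

\begin{proof}
Approximate the first $k+1$ eigenfunctions in $W^{1,2}(\gamma)$ by orthonormal compactly supported functions $f_0,\dots,f_k$. Apply \eqref{scalar} to $\sum_i\pm f_i$, with independent random signs, for which $\Lambda=1$. In the limit, $\sum_{i=0}^k(1-\mu_i)\le1+(n+2)/p$.
\end{proof}

\section{Entropy of $\F$-stable self-shrinkers}

Theorem \ref{thm-main} and its corollaries all follow from one local statement. Here $\|d\phi\|$ denotes the operator norm.

\begin{prop}\label{prop-local}
For each $n\ge2$ there are constants $R=R(n)$ and $C(n)$ with the following property. Let $M^n$ be an $\F$-stable self-shrinker and let $\Omega=x^{-1}(\bar B_R)$. Let $\phi:\Omega\to\R^m$ be a Lipschitz map whose fibers have measure zero, and suppose that
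\begin{equation}\label{Theta}
\int_{\phi^{-1}(\bar B_r(z))}\|d\phi\|^n\,d\mu\le\Theta r^n\qquad\text{for all }z\in\R^m,\ r>0 .
\end{equation}
Then $\lambda(M)\le C(n)\Theta$.
\end{prop}

\begin{proof}
We may assume $p\ge1$, since a plane is $\F$-stable in every codimension. Fix the following constants, which depend only on $n$:
\begin{gather*}
a=n+3,\qquad q=4a,\qquad k=2a+1,\qquad J=3k-2,\\
\delta_i=\tfrac18q^{-i}\quad(0\le i\le J),\qquad \ell=16\log(1/\delta_J),\qquad R^2=4k/\delta_J .
\end{gather*}
Put $\varepsilon=(\Theta/\lambda(M))^{2/n}$. We must bound $\varepsilon$ from below.

\smallskip
\emph{Step 1: a sequence of scales.}
Let $\chi=(1-|x|/R)_+$. By \eqref{basic}, the set $\{s\le2n\}$ has $\gamma$-measure at least $1/2$. On this set $\chi\ge1/2$, because $R^2\ge8n$. So the measure $\nu=\phi_*(\chi^2\gamma)$ on $\R^m$ has total mass between $1/8$ and $1$. It has compact support and no atoms.

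Let $r_i$ be the least radius of a closed ball of $\nu$-mass at least $\delta_i$, and let $\bar B_{r_i}(z_i)$ be such a ball. The least radius is attained by compactness, and it is positive because $\nu$ has no atoms. By minimality,
\begin{equation}\label{small}
\nu(B)\le\delta_i\quad\text{for every open ball $B$ of radius $r_i$.}
\end{equation}
Define
\[
D_i=\phi^{-1}\big(\bar B_{2r_i}(z_i)\big),\qquad
g_i=\chi\cdot\min\Big\{1,\Big(2-\frac{|\phi-z_i|}{r_i}\Big)_+\Big\},
\]
and extend $g_i$ by zero outside $\Omega$. Then $0\le g_i\le\chi$, and $g_i$ is supported in $D_i$. H\"older's inequality for the probability measure $\gamma$, together with \eqref{Theta}, gives
\begin{equation}\label{holder}
r_i^{-2}\int_{D_i}\|d\phi\|^2\le r_i^{-2}\Big(\frac{\Theta(2r_i)^n}{(2\pi)^{n/2}\lambda(M)}\Big)^{2/n}\le\varepsilon .
\end{equation}
Consequently
\begin{equation}\label{gi}
\int g_i^2\ge\delta_i,\qquad\int|\nabla g_i|^2\le2R^{-2}+2\varepsilon .
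\end{equation}

\smallskip
\emph{Step 2: two consecutive scales are comparable.}
Suppose that $r_{i+1}\ge r_i/4$ for some $0\le i<J$. Let $\xi$ be a centered Gaussian vector in $\R^m$ with covariance $2\ell r_i^{-2}\,\mathrm{Id}$. Let $\vartheta$ be independent of $\xi$ and uniform in $[0,2\pi]$. Consider the random function
\[
f=\sqrt2\,g_i\cos(\la\xi,\phi\ra+\vartheta).
\]
Its covariance has kernel
\[
K(w,w')=g_i(w)g_i(w')\,e^{-\ell|\phi(w)-\phi(w')|^2/r_i^2},\qquad w,w'\in\Omega .
\]
We integrate separately over the open ball of radius $r_{i+1}$ about $\phi(w)$ and over its complement. By \eqref{small},
\begin{align*}
\int K(w,w')\chi(w')\,d\gamma(w')
&\le\chi(w)\int_{\R^m}e^{-\ell|\phi(w)-z|^2/r_i^2}\,d\nu(z)\\
&\le\chi(w)\big(\delta_{i+1}+e^{-\ell/16}\big)\le2\delta_{i+1}\chi(w).
\end{align*}
By the Schur test, the covariance has norm at most $2\delta_{i+1}$. Also $\E f^2=g_i^2$, and
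\[
\E|\nabla f|^2=|\nabla g_i|^2+g_i^2\,\E|\nabla\la\xi,\phi\ra|^2\le|\nabla g_i|^2+2n\ell r_i^{-2}\|d\phi\|^2\,1_{D_i}.
\]
The last bound is independent of $m$ because $d\phi$ has rank at most $n$. Now \eqref{scalar}, \eqref{holder} and \eqref{gi} give
\begin{equation}\label{case1}
\tfrac12\delta_i=\delta_i-2a\delta_{i+1}\le2R^{-2}+(2+2n\ell)\varepsilon .
\end{equation}

\smallskip
\emph{Step 3: all scales are separated.}
Suppose instead that $r_{i+1}<r_i/4$ for all $0\le i<J$. For $j\ge1$ we have $2r_j<r_{j-1}$, so $\int_{D_j}\chi^2\le\delta_{j-1}$ by \eqref{small}. Let $f_i=g_i/\|g_i\|_{L^2}$. For $i<j$,
\[
0\le\int f_if_j\le\frac{\delta_{j-1}}{\sqrt{\delta_i\delta_j}}=q^{1-(j-i)/2}.
\]
Keep only the $k$ indices $i=1,4,7,\dots,J$. Since $q\ge16$, the off-diagonal entries in each row of the Gram matrix of these $f_i$ sum to at most
\[
2\sum_{l\ge1}q^{1-3l/2}<1 .
\]
So the Gram matrix has norm at most $2$. The same holds for the covariance of $f=\sum_i\pm f_i$, where the signs are independent and random. By \eqref{scalar} and \eqref{gi},
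\begin{equation}\label{case2}
1=k-2a\le\sum_i\int|\nabla f_i|^2\le\frac{k}{\delta_J}\big(2R^{-2}+2\varepsilon\big).
\end{equation}

\smallskip
Each of \eqref{case1} and \eqref{case2} implies $\delta_J/k\le2R^{-2}+(2+2n\ell)\varepsilon$. Since $2R^{-2}=\delta_J/(2k)$, we conclude that
\[
\varepsilon\ge\frac{\delta_J}{4k(1+n\ell)} .
\]
The right side depends only on $n$, which proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
If $\phi$ is a conformal immersion, then $\|d\phi\|^nd\mu=d\mu_\phi$, and the fibers of $\phi$ in the compact set $\Omega$ are finite. The inequality $\F_{z,r^2}(\phi)\le\lambda(\phi)$ gives \eqref{Theta} with $\Theta=e^{1/4}(4\pi)^{n/2}\lambda(\phi)$. Now apply Proposition \ref{prop-local}.
\end{proof}

In both corollaries it suffices to bound $\lambda(M)$, because $\dim\operatorname{span}M\le C(n)\lambda(M)$ by \cite{CM2}.

\begin{proof}[Proof of Corollary \ref{cor-conf}]
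For a conformal immersion $\psi:M\to\SS^m$, let $V_c(\psi)$ be the supremum of the volumes of its images under M\"obius transformations. Then $V_c(M)$ is the infimum of $V_c(\psi)$, and we may restrict to $m>n$.

Let $\phi$ be the stereographic projection of $\psi$ from a point outside its image. Given $z$ and $r$, compose $(\phi-z)/r$ with inverse stereographic projection. The result is a M\"obius image of $\psi$. Inverse stereographic projection multiplies lengths at $\zeta\in\R^m$ by $2/(1+|\zeta|^2)$, which is at least $1$ on the unit ball. So \eqref{Theta} holds with $\Theta=V_c(\psi)$, and (1) follows.

For (2), apply Theorem \ref{thm-main} to the conformal embedding $M\to\SS^n\subset\R^{n+1}$. Its entropy is at most that of the round sphere.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-genus}]
Take $R_0=2R(2)$, and choose a regular value $R'\in(R(2),R_0)$ of $|x|$. Let $S$ be one of the finitely many components of $x^{-1}(\bar B_{R'})$. Cap its boundary circles with discs and extend the metric smoothly. This gives a closed surface $\hat S$ of genus at most $g$.

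If $\hat S$ is orientable, the Riemann--Roch theorem gives a nonconstant meromorphic function on $\hat S$ of degree at most $g+1$. We regard it as a map $\phi_S$ to the unit sphere in $\R^3$.

If $\hat S$ is not orientable, take such a function $\psi_0$ on the orientation cover, and let $\iota$ be the antiholomorphic deck transformation. At least one of
\[
\psi_0+\overline{\psi_0\circ\iota},\qquad\sqrt{-1}\,\big(\psi_0-\overline{\psi_0\circ\iota}\big)
\]
is nonconstant. Call it $\psi$. It has degree at most $2(g+1)$ and satisfies $\psi\circ\iota=\bar\psi$. Write $\psi=(\psi_1,\psi_2,\psi_3)$ as a map to the unit sphere, with conjugation acting by $\psi_3\mapsto-\psi_3$. Then $\phi_S=(\psi_1,\psi_2,|\psi_3|)$ descends to $\hat S$.

In both cases $\phi_S$ is Lipschitz, conformal almost everywhere, and at most $2(g+1)$-to-one. By the area formula it satisfies \eqref{Theta} with $\Theta\le C(1+g)$. Number the components, and translate the image of the $j$-th one by $(10j,0,0)$. A ball of radius $r\le1$ meets at most one of the translated spheres, and a ball of radius $r\ge1$ meets at most $2r$ of them. So the resulting map on $\Omega$ still satisfies \eqref{Theta} with $\Theta\le C(1+g)$, after enlarging $C$. Proposition \ref{prop-local} completes the proof.
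\end{proof}

\section{$\F$-stability for symmetric self-shrinkers}

The second variation along linear vector fields has trace zero. Under the hypotheses of Theorem \ref{thm-sym} this leaves so little positivity that a quadratic multiple of $H$ destroys it.

\begin{proof}[Proof of Theorem \ref{thm-sym}]
By \eqref{stab}, $M$ is still $\F$-stable in its linear span, so we may assume that the span is $\R^N$. If $p=0$, then $M$ is a plane. If $p=1$, the conclusion is the classification in \cite{CM1}: a complete embedded $\F$-stable hypersurface with polynomial volume growth is a hyperplane or the round sphere. We assume $p\ge2$, so that $h>0$, and derive a contradiction.

Set
\[
\beta=\frac1{h^2}\int s|H|^2,\qquad\theta=\frac1{h^2}\int|x^T|^2|H|^2 .
\]
Since $|x^T|^2=s-|H|^2$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{moments}
0\le\theta\le\beta-h^2,\qquad\frac1{h^2}\int s^2|H|^2\ge\beta^2 .
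\end{equation}

Let $\chi$ be a smooth radial cutoff with $0\le\chi\le1$ and $|\nabla\chi|\le1$, equal to $1$ on a large ball. An arrow below denotes the limit as this ball exhausts $\R^N$. All integrands supplied by Lemma \ref{lem-form} grow at most polynomially, so these limits follow from dominated convergence. In particular no bound on $A$ is needed.

\smallskip
\emph{Step 1: the fields $x_aH$.}
By irreducibility, every invariant symmetric bilinear form on $\R^N$ is a multiple of the inner product. The matrix $\int x_a\la H,e_b\ra$ is symmetric. Indeed, $H=x^T-x$, and by \eqref{basic}
\[
\int\la\nabla s,x_a\nabla x_b-x_b\nabla x_a\ra=-\int s\,(x_a\LL x_b-x_b\LL x_a)=0 .
\]
Taking traces, we find
\begin{equation}\label{iso}
\int x_a\la H,e_b\ra=-\frac{h^2}{N}\delta_{ab},\qquad\int\la e_a^\perp,e_b^\perp\ra=\frac pN\delta_{ab}.
\end{equation}

As $\R^N$-valued functions, $\chi x_aH$ is even under $x\mapsto-x$ and $H$ is odd, so they are orthogonal. By Lemma \ref{lem-form}(1) and \eqref{iso},
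\[
\sum_a\I(\chi x_aH)\to h^2(n-2\beta),\qquad
\sum_{a,j}\Big(\int\la\chi x_aH,V_j\ra\Big)^2\to\frac{h^4}{p}.
\]
Hence \eqref{stab} and $p\ge2$ give
\begin{equation}\label{first}
\beta\le\frac n2+\frac{h^2}{4}.
\end{equation}

\smallskip
\emph{Step 2: linear fields and quadratic multiples of $H$.}
Decompose
\[
x_ae_b^\perp=Y_{ab}+Z_{ab}+\frac{\delta_{ab}}{N}x^\perp ,
\]
where $Y_{ab}$ is symmetric and trace-free in $a,b$, and $Z_{ab}$ is skew. Put $Q_{ab}=x_ax_b-\frac sN\delta_{ab}$. We compute three limits.

First, Lemma \ref{lem-form}(1),(3) and \eqref{basic} give
\[
\sum_{a,b}\I(\chi x_ae_b^\perp)\to p\int(n-s)=0,\qquad\I(\chi Z_{ab})\to0,\qquad\I(\chi x^\perp)\to-2h^2 .
\]
The three parts of the decomposition are orthogonal after summation over $a$ and $b$. Therefore
\begin{equation}\label{YY}
\sum_{a,b}\I(\chi Y_{ab})\to\frac{2h^2}{N}.
\end{equation}

Second, since $Q$ is symmetric and trace-free and $x^\perp=-H$,
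\[
\sum_{a,b}\I(\chi Y_{ab},\chi Q_{ab}H)=\sum_{a,b}\I(\chi x_ae_b^\perp,\chi x_ax_bH)+\frac1N\I(\chi H,\chi sH).
\]
Apply Lemma \ref{lem-form}(2) with $f=g=\chi x_a$ to the first term, and Lemma \ref{lem-form}(1) to the second. This gives
\begin{equation}\label{YQ}
\sum_{a,b}\I(\chi Y_{ab},\chi Q_{ab}H)\to h^2\Big[\Big(1-\frac2N\Big)\beta-n\Big].
\end{equation}

Third, we have
\[
\sum_{a,b}Q_{ab}^2=\Big(1-\frac1N\Big)s^2,\qquad\sum_{a,b}|\nabla Q_{ab}|^2=2ns+2\Big(1-\frac2N\Big)|x^T|^2 .
\]
So Lemma \ref{lem-form}(1) and \eqref{moments} give
\begin{equation}\label{QQ}
\lim\sum_{a,b}\I(\chi Q_{ab}H)\le2h^2\Big[n\beta+\Big(1-\frac2N\Big)\theta-\Big(1-\frac1N\Big)\beta^2\Big].
\end{equation}

For $t\in\R$, consider the fields $W_{ab}=\chi(tY_{ab}+Q_{ab}H)$. They are odd under $x\mapsto-x$, so they are orthogonal to every $y^\perp$. The matrix $\int\la W_{ab},H\ra$ is symmetric, trace-free and invariant, so it vanishes. Thus \eqref{stab} gives $\sum_{a,b}\I(W_{ab})\ge0$ for every $t$. The limiting quadratic polynomial in $t$ therefore has nonpositive discriminant, and \eqref{YY}--\eqref{QQ} yield
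\[
\Big[n-\Big(1-\frac2N\Big)\beta\Big]^2\le\frac4N\Big[n\beta+\Big(1-\frac2N\Big)\theta-\Big(1-\frac1N\Big)\beta^2\Big].
\]
Expanding, and using $8(N-2)\le N^2$ and \eqref{moments}, we obtain
\begin{equation}\label{second}
(n-\beta)^2\le\frac{4(N-2)}{N^2}\,\theta\le\frac12(\beta-h^2).
\end{equation}

\smallskip
\emph{Step 3: conclusion.}
Recall that $0<h^2\le n$. By \eqref{first}, the right side of \eqref{second} is at most $\frac n4-\frac38h^2$. On the other hand,
\[
(n-\beta)^2\ge\Big(\frac n2-\frac{h^2}4\Big)^2\ge\frac{n(n-h^2)}4\ge\frac n4-\frac{h^2}{4}.
\]
These two bounds contradict $h>0$.
\end{proof}

\begin{rem}
Embeddedness was used only to quote \cite{CM1} when $p=1$. For $p\ge2$ the argument applies to immersions, provided that the group acts on $M$ and $x$ is equivariant.
\end{rem}

\section{Entropy stable self-shrinkers}

Suppose that a self-shrinker is $\F$-unstable and does not split off a line. Then it has a compactly supported variation along which the entropy strictly decreases. This is proved in \cite{CM1} for hypersurfaces, and is stated in arbitrary codimension in \cite[Proposition 8.1]{ALW}. Combining it with Theorem \ref{thm-main}, Corollary \ref{cor-genus} and Theorem \ref{thm-sym} gives the following.

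\begin{corr}
Let $M^n$, $n\ge2$, be a self-shrinker that does not split off a line. Suppose that one of the following holds, with the constants of section 1.
\begin{enumerate}
\item $M$ has a conformal immersion $\phi$ into some Euclidean space with $C(n)\lambda(\phi)<\lambda(M)$.
\item $n=2$, every component of $x^{-1}(B_{R_0})$ has genus at most $g$, and $\lambda(M)+\dim\operatorname{span}M>C(1+g)$.
\item $M$ is embedded, has the symmetry described in Theorem \ref{thm-sym}, and is not $\SS^n(\sqrt n)$.
\end{enumerate}
Then there are arbitrarily small compactly supported perturbations of $M$ with entropy strictly less than $\lambda(M)$.
\end{corr}

\end{document}
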